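\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}

\title{\textbf{Testing Acyclicity with Access to Incoming and Outgoing Edges}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Acyclicity} was one of the first properties of directed graphs to be studied in property testing. In the bidirectional bounded degree model, a tester may query both the outgoing and the incoming edges of a vertex. It must distinguish acyclic graphs from graphs that remain cyclic after any $\eps n$ edges are deleted. Bender and Ron (2002) proved that this takes $\Omega(n^{1/3})$ queries. Stronger bounds for general testers have since been obtained only when incoming edges cannot be queried.

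We show that for every $\eta>0$ there is a constant $\eps>0$ such that \emph{testing acyclicity in the bidirectional model requires $n^{1-\eta}$ queries}. The bound holds for adaptive testers with two-sided error, on simple graphs with in-degrees and out-degrees at most $2$. Hence no tester has query complexity $g(\eps)\cdot n^{1-c}$, for any function $g$ and any constant $c>0$.
\end{abstract}

\section{Introduction}

A directed graph is \emph{acyclic} if it has no directed cycle. Checking this is a basic step in scheduling, deadlock detection and dependency analysis, and a depth-first search does it in linear time. It is natural to ask whether one can be much faster if it is enough to reject graphs that are \emph{far} from acyclic.

We study this question in the framework of \emph{property testing} \cite{Gol17}, for graphs of bounded degree. There are two standard ways to access a directed graph. In the \emph{unidirectional} model an algorithm can query only the outgoing edges of a vertex. In the \emph{bidirectional} model it can query the incoming edges as well. Bender and Ron \cite{BR02} proved a lower bound of $\Omega(n^{1/3})$ queries for testing acyclicity, valid in both models. The complexity in the bidirectional model was later posed as an open problem by Ron \cite{Ron11}. To our knowledge, $\Omega(n^{1/3})$ has remained the best lower bound in that model for testers with two-sided error.

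Our main result (Theorem~\ref{thm:main}) is that \emph{the exponent tends to $1$ as $\eps$ tends to $0$}: for every $\eta>0$ there is a constant $\eps>0$ for which $n^{1-\eta}$ queries are necessary in the bidirectional model.

Our construction resembles, and takes the term \emph{arm} from, the lower bound of Czumaj, Sohler and Walzer \cite{CSW25} for testing DFS numberings. They build good and bad graphs from long \emph{arms} so that both contain the same local pieces in the same proportions. An algorithm then has only two ways to learn anything: it can \emph{walk} a long way along an arm, or it can wait for two of its samples to \emph{collide}. With $o(n^{1/3})$ queries neither happens.

With almost $n$ queries both happen many times, so we count these events instead of excluding them. We hide graphs in the middle of an arm of length $3L$, and show that $Q$ queries produce only $O(Q/L)$ long walks and collisions. An encoding argument shows that each such event lets the algorithm follow only a few hidden edges. So $Q$ queries to the arm can be simulated by roughly $Q/L$ queries to the hidden graphs, together with a sparse random sample of their local pieces. We then \emph{nest arms inside arms} until no queries are left. What remains is the sample of local pieces, and these are the same in good and bad graphs.

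\subsection{Related work}

The bounded degree model is due to Goldreich and Ron \cite{GR02}. They showed that cycle-freeness of \emph{undirected} graphs is testable with a number of queries independent of $n$. With one-sided error its complexity is $\widetilde\Theta(\sqrt n)$ for constant $\eps$ \cite{GR02,CGRSSS14}. For \emph{dense} directed graphs, acyclicity is testable with $\mathrm{poly}(1/\eps)$ queries \cite{BR02}.

For bounded degree directed graphs, the progress since \cite{BR02} has been in the unidirectional model. Chen, Randolph, Servedio and Sun \cite{CRSS22} proved a lower bound of $\widetilde\Omega(n^{5/9})$ for one-sided error. Yoshida \cite{Yos26} proved $\widetilde\Omega(n^{2/3})$ for one-sided error and $\Omega(\sqrt n)$ for two-sided error. The closest result to ours is by Czumaj, Peng and Wang \cite{CPW26}, who proved a two-sided lower bound of $\Omega(n^{1-\eta})$ in the unidirectional model, with $\eps$ depending on $\eta$. Theorem~\ref{thm:main} gives the same exponent against the stronger oracle, and its proof does not use their result. Unidirectional lower bounds do not transfer in general: there are properties testable with a constant number of bidirectional queries whose unidirectional exponent is arbitrarily close to $1$ \cite{PW23}.

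Several ingredients of our proof have precedents. Random layered graphs are the acyclic instances of \cite{BR02}, whose analysis also balances walks against collisions. In \cite{CRSS22}, a layered graph is used to make the cyclic part expensive to recognize. A recursive construction in which each level hides the next one behind much larger degrees was used by Behnezhad, Roghani and Rubinstein \cite{BRR24} for estimating maximum matchings. The encoding argument is an instance of the standard union bound over short advice strings.

\section{Preliminaries: The model}

\subsection{Bounded degree model for directed graphs}

The input is a simple directed graph on the vertex set $[n]=\{1,\dots,n\}$, with in-degrees and out-degrees bounded by a constant. The algorithm knows $n$ and can ask two types of queries.
\begin{itemize}
\item \textbf{Out-neighbor queries} return the $i$th out-neighbor of a vertex $v$, or report that there is none.
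\item \textbf{In-neighbor queries} do the same for the $i$th in-neighbor.
\end{itemize}

\begin{definition}[\textbf{$\eps$-far from acyclic}]
A directed graph on $n$ vertices is \emph{$\eps$-far from acyclic} if more than $\eps n$ edges must be deleted to make it acyclic. An \emph{$\eps$-tester} accepts every acyclic graph, and rejects every graph that is $\eps$-far from acyclic, each with probability at least $2/3$.
\end{definition}

Normalizing the distance by the degree bound would change $\eps$ only by a constant factor.

\subsection{Modules}

A \emph{module of degree $d$} is a finite set of vertices, each with exactly $d$ \emph{in-stubs} and $d$ \emph{out-stubs}, together with a partial matching of out-stubs to in-stubs. Each matched pair is a directed edge, and parallel edges are allowed. Unmatched stubs are called \emph{terminals}. A module has equally many in-terminals and out-terminals.

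Distances, balls, components, trees and girth always ignore the directions of edges. A ball of radius $r$ in a module of degree $d$ has at most $(2d)^{r+1}$ vertices.

\section{Basic properties of expanders and random seeds}

We use the Ramanujan graphs of Lubotzky, Phillips and Sarnak with $p=5$.

\begin{fact}[\cite{LPS88}]\label{fact:lps}
For every sufficiently large prime $q\equiv1\pmod4$ there is a group $\Gamma$ of order $q(q^2-1)$ or $q(q^2-1)/2$, with six distinct elements $s_1^{\pm1},s_2^{\pm1},s_3^{\pm1}$, whose $6$-regular Cayley graph has girth at least $2\log_5q$ and second largest eigenvalue at most $2\sqrt5$.
\end{fact}

Let $X$ be the directed graph on $\Gamma$ with edges $u\to us_i$ for $u\in\Gamma$ and $i=1,2,3$. Every left translation $u\mapsto gu$ is an automorphism of $X$.

\begin{lemma}\label{lem:Xfar}
At least $|\Gamma|/6$ edges must be deleted to make $X$ acyclic.
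\end{lemma}

\begin{proof}
Split a topological order of the remaining graph into two equal halves. By the eigenvalue bound, at least $(6-2\sqrt5)|\Gamma|/4\ge|\Gamma|/3$ edges of $X$ join the halves. In-degrees equal out-degrees in $X$, so exactly half of these edges point backwards. All of those were deleted.
\end{proof}

\begin{lemma}\label{lem:seeds}
Consider a graph in which every ball of radius $r$ has at most $b$ vertices, and a vertex set $U$. Make each vertex a \emph{seed} independently with probability $\rho$. With probability at least $1-e^{-\rho|U|/3}$, at most $2\rho b|U|$ vertices of $U$ are within distance $r$ of a seed.
\end{lemma}

\begin{proof}
Let the weight of a vertex be $1/b$ times the number of vertices of $U$ in its ball. The weights lie in $[0,1]$ and sum to at most $|U|$. By a Chernoff bound, the total weight of the seeds exceeds $2\rho|U|$ with probability at most $e^{-\rho|U|/3}$.
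\end{proof}

\section{Testing acyclicity requires \texorpdfstring{$n^{1-\eta}$}{almost linearly many} queries}

\begin{theorem}\label{thm:main}
For every $0<\eta\le1/2$ there is an $\eps>0$ such that, for all sufficiently large $n$, every $\eps$-tester for acyclicity in the bidirectional model makes at least $n^{1-\eta}$ queries. This holds already for in-degrees and out-degrees at most $2$. One can take $\eps=\exp(-(1/\eta)^{O(1/\eta)})$.
\end{theorem}

\paragraph{Outline.}
In Section~\ref{sec:construction} we construct \emph{good} and \emph{bad} random modules $G_j$ and $B_j$ for $j=0,\dots,k$. In Section~\ref{sec:properties} we check that good modules are acyclic and bad modules are far from acyclic. In Section~\ref{sec:hardness} we prove by induction on $j$ that they are hard to distinguish. In Section~\ref{sec:together} we turn them into simple graphs of small degree.

\paragraph{Parameters.}
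Fix an integer $k\ge1$. All asymptotic notation refers to $n\to\infty$ with $k$ fixed, and $n$ is always assumed to be large enough. Let
\[
L=\lfloor n^{1/(k+4)}\rfloor,\qquad b=L^{1/(4k+4)},\qquad R=\lfloor L/b^2\rfloor,\qquad K=40(k+4)^3 .
\]
Arms will have $3L$ layers, $b$ will bound the sizes of balls, and $R$ is the factor gained at each level. Let $d_0=3$, and for $1\le j\le k$ let
\[
d_j=(2d_{j-1})^{K+1},\qquad h_j=\left\lceil\frac{8\ln n}{K\ln(2d_{j-1})}\right\rceil .
\]
Level $j\in\{0,\dots,k\}$ has degree $d_j$. Its radius, seed density and query budget are
\[
r_j=h_{j+1}+\dots+h_k,\qquad \rho_j=L^{-2}b^{2(k-j)},\qquad Q_j=R^j-1 .
\]
In particular, $r_k=0$ and $Q_0=0$. Finally, let $\Delta=(k+4)(2r_0+1)$ and $a=\Delta+2$.

\begin{fact}\label{fact:par}
The parameters satisfy the following.
\begin{itemize}
\item[\rm(P1)] $\bigl(d_{j-1}/(d_j-1)\bigr)^{h_j}\le n^{-8}$ and $h_j(2d_{j-1})^{h_j}\le b$, for $1\le j\le k$.
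\item[\rm(P2)] $(2d_j)^{r_j+1}\le b$, for $0\le j\le k$.
\item[\rm(P3)] $2\Delta+2\le\ln L$.
\item[\rm(P4)] $b\le L^{1/8}$, $\;L^{-2}\le\rho_j\le L^{-3/2}$, $\;Q_j\le L^j$, and $Q_k\ge L^{k-1}$.
\end{itemize}
\end{fact}

\begin{proof}
The first part of (P1) holds because $(d_j-1)/d_{j-1}\ge(2d_{j-1})^K$. We have $(2d_{j-1})^{h_j}=O(n^{8/K})$, and $r_j\le kh_{j+1}$ for $j<k$. So the two quantities compared with $b$ in (P1) and (P2) are $O(n^{8k/K}\log n)$. This is $o(b)$, since $32k(k+1)(k+4)<K$. For (P3), $r_0\le8k(k+4)(\ln L)/K+O(1)$, and so $2\Delta+2\le0.8\ln L+O(1)$. Property (P4) follows from $k\ge1$ and $b^{2k}\le L^{1/2}$.
\end{proof}

\subsection{Construction of good and bad random modules}\label{sec:construction}

Choose a prime $q\equiv1\pmod4$ in $[2L,4L]$, which exists by the prime number theorem for arithmetic progressions. Take $\Gamma$ and $X$ from Fact~\ref{fact:lps}. Then $L^3\le|\Gamma|\le64L^3$, and by (P3) the girth of $X$ exceeds $2\Delta+2$.

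\paragraph{Base modules.}
The modules $G_0$ and $B_0$ have degree $3$ and vertex set $\Gamma\times[2a]$. Each edge $u\to v$ of $X$ gives the following edges.
\begin{itemize}
\item In $G_0$: $(u,i)\to(v,i+1)$ for $1\le i<2a$.
\item In $B_0$: $(u,i)\to(v,i+1)$ for $1\le i<a$, and $(u,i)\to(v,i)$ for $a<i\le2a$.
\end{itemize}
In both modules the in-terminals are the in-stubs of $\Gamma\times\{1\}$. The out-terminals are the out-stubs of $\Gamma\times\{2a\}$ in $G_0$, and of $\Gamma\times\{a\}$ in $B_0$. We call the edges of these modules \emph{base edges}, and we call $\{u\}\times[2a]$ the \emph{fiber} of $u$.

The projection to $X$ is injective on the edges at each vertex, so both modules have girth larger than $2\Delta+2$. The translations $(u,i)\mapsto(gu,i)$ are automorphisms of both modules, and they preserve terminals.

\paragraph{Arms.}
Suppose that $G_{j-1}$ and $B_{j-1}$ have degree $d_{j-1}$, and that each has $m_{j-1}$ vertices and $\tau_{j-1}$ in-terminals. Let
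\[
u_j=(d_j-d_{j-1})m_{j-1}+\tau_{j-1}.
\]
The module $G_j$ is an \emph{arm} with layers $1,\dots,3L$ of two kinds.
\begin{itemize}
\item Layers $L+1,\dots,2L$ are \emph{core layers}. Each consists of $d_j$ independent copies of $G_{j-1}$, called \emph{inner modules}. Each of their vertices gets $d_j-d_{j-1}$ additional in-stubs and equally many additional out-stubs.
\item The other layers are \emph{plain}. Each consists of $u_j$ new vertices, with $d_j$ in-stubs and $d_j$ out-stubs each, and has no edges inside it.
\end{itemize}
Every layer now has exactly $d_ju_j$ unmatched stubs of each direction. For each $i<3L$, match the unmatched out-stubs of layer $i$ to the unmatched in-stubs of layer $i+1$ by an independent, uniformly random bijection. We call this bijection a \emph{junction}, and the two sets of stubs its \emph{sides}.

The module $B_j$ is built in the same way from $B_{j-1}$. Both have degree $d_j$, the same number $m_j$ of vertices, and the same number of terminals. Their terminals lie only in layers $1$ and $3L$. The terminals of the inner modules have been absorbed into junctions, so the degrees do not reveal where an inner module begins or ends. This matters when edges can be followed in both directions.

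\subsection{Properties of good and bad modules}\label{sec:properties}

Since $\tau_{j-1}\le d_{j-1}m_{j-1}$ and $d_j\ge2d_{j-1}$, every layer of $G_j$ or $B_j$ has between $u_j$ and $2u_j$ vertices. The core layers contain at least a third of all vertices. By induction,
\begin{equation}\label{eq:sizes}
L^{j+3}\le m_j=O(L^{j+3}\log L),\qquad u_j\ge m_{j-1}\ge L^{j+2}.
\end{equation}

\begin{lemma}\label{lem:goodbad}
The module $G_k$ is always acyclic. Making $B_k$ acyclic always requires deleting at least $m_k/(12\cdot3^k)$ edges.
\end{lemma}

\begin{proof}
Every edge of $G_0$ increases the second coordinate. Every edge of $G_j$ goes to the next layer or lies in an inner module. So $G_k$ is acyclic by induction.

The module $B_0$ contains $a$ disjoint copies of $X$, so by Lemma~\ref{lem:Xfar} it requires $a|\Gamma|/6=m_0/12$ deletions. Disjoint copies of $B_0$ cover at least a $3^{-k}$ fraction of the vertices of $B_k$.
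\end{proof}

\subsection{Hardness of distinguishing good from bad modules}\label{sec:hardness}

For the induction we consider algorithms that get many local pieces of the input for free.

\begin{definition}[\textbf{Explorers}]
The input of a \emph{level-$j$ explorer} consists of a known number of independent copies of a module, with at most $n$ vertices in total. The copies are numbered. The input is \emph{good} if the module is $G_j$, and \emph{bad} if it is $B_j$. There are two phases.
\begin{description}
\item[Free phase.] Each vertex becomes a \emph{seed} independently with probability $\rho_j$. All edges incident to vertices at distance less than $r_j$ from a seed become \emph{exposed}. The seeds and the endpoints of exposed edges become \emph{known}. The known vertices receive the names $1,2,\dots$ in uniformly random order. At each of them, the in-stubs and the out-stubs are numbered uniformly at random.
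\item[Query phase.] The explorer makes at most $Q_j$ adaptive queries. A query specifies a stub of a known vertex that is neither a terminal nor part of an exposed edge. Its edge becomes exposed. If the other endpoint is already known, the query is a \emph{collision}. Otherwise the query \emph{discovers} that endpoint, which becomes known and receives the next name. Its arrival stub gets number $1$ among the stubs of that direction, and its other stubs are numbered uniformly at random.
\end{description}
The explorer sees the exposed edges, described by names and stub numbers. For every known vertex it also sees the number of its copy, whether it is a seed, and which of its stubs are terminals. This information is the \emph{transcript}. At the end, the explorer accepts or rejects.
\end{definition}

We also need to know that an explorer never concentrates its knowledge in one place.

\begin{definition}[\textbf{Sparse states}]
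The \emph{state}, consisting of the known vertices and the exposed edges, is \emph{sparse} if the following hold.
\begin{itemize}
\item[\rm(S1)] On each side of each junction, at every depth of nesting, at most a $1/L$ fraction of the stubs belong to known vertices.
\item[\rm(S2)] Each base module has at most $|\Gamma|/L$ known vertices.
\item[\rm(S3)] In each base module, the known vertices and the exposed base edges form a forest. Each of its components has at most $L/2$ vertices and diameter at most $\Delta$.
\end{itemize}
\end{definition}

A state contained in a sparse state is sparse. The following lemma is the heart of the proof. Its $o(1)$ terms are uniform over all explorers and all numbers of copies.

\begin{lemma}\label{lem:central}
For $0\le j\le k$, every level-$j$ explorer satisfies the following.
\begin{itemize}
\item[\rm(i)] Its acceptance probabilities on the good and the bad input differ by $o(1)$.
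\item[\rm(ii)] On either input, its final state is sparse with probability $1-o(1)$.
\end{itemize}
\end{lemma}

We first treat $j=0$. We then prove two lemmas about a single level and combine them in the induction step.

\subsubsection{Base modules have the same local pieces}

\begin{proof}[Proof of Lemma~\ref{lem:central} for $j=0$]
Since $Q_0=0$, there is only the free phase. Project each copy of the module to its own copy of $X$. Call a vertex of $X$ \emph{marked} if its fiber contains a seed. On both inputs, vertices are marked independently with the same probability, which is at most $2a\rho_0$. Let $Y$ be the subgraph induced by the vertices within distance $r_0$ of a marked vertex.

Link two vertices if their distance is at most $2r_0+1$. By (P2), each vertex has at most $b^2$ links. So the expected number of sets of $k+5$ marked vertices that are connected by links is
\[
O\bigl(n\,(2a\rho_0b^2)^{k+5}\bigr)=O(nL^{-k-5})=o(1).
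\]
Assume that there is no such set. Then each component $T$ of $Y$ is a union of at most $k+4$ balls of radius $r_0$. It has at most $(k+4)b\le L/2$ vertices and diameter at most $\Delta$. If it had a cycle, it would have one of length at most $2\Delta+1$. So $T$ is a tree.

Choose $\chi:V(T)\to\mathbb Z$ with minimum $0$ such that $\chi(v)=\chi(u)+1$ for every edge $u\to v$ of $T$. Its maximum $\delta$ is at most $\Delta=a-2$. The part of $G_0$ above $T$ is the disjoint union of the pieces
\[
P_s=\{(u,\chi(u)+s):u\in V(T),\ 1\le\chi(u)+s\le2a\},\qquad s\in\mathbb Z .
\]
The part of $B_0$ above $T$ is the disjoint union of the pieces $P'_s$, defined with $a$ in place of $2a$, and the $a$ pieces $V(T)\times\{i\}$ with $i>a$. We pair these pieces as follows.
\begin{itemize}
\item For $s\le1$, the pieces $P_s$ and $P'_s$ are identical, including their terminals.
\item For $s\ge2a-\delta$, subtracting $a$ from the second coordinate maps $P_s$ to $P'_{s-a}$ and preserves terminals.
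\item All remaining pieces are full copies of $T$ without terminals. There are $2a-\delta-2$ of them in $G_0$, and $(a-\delta-2)+a$ of them in $B_0$.
\end{itemize}
This gives an isomorphism $\varphi$ between the parts of the two inputs above $Y$. It preserves fibers and terminals, and it depends only on the set of marked vertices. Mapping the seeds by $\varphi$ preserves their distribution, because it only permutes each fiber. The free phase takes place entirely above $Y$, so under this coupling the transcripts can be made equal. This proves (i).

Each component of the exposed edges lies in a single piece, so it is isomorphic to a subtree of some $T$. This gives (S3). By Lemma~\ref{lem:seeds} and $\rho_0m_0\ge L$, with probability $1-o(1)$ every base module has at most $4a\rho_0b|\Gamma|\le|\Gamma|/L$ known vertices. This gives (S2). There are no junctions, so (ii) follows.
\end{proof}

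\subsubsection{Collisions are rare}

\begin{lemma}\label{lem:collisions}
For every level-$j$ explorer, on either input, the expected number of queries that are made in a sparse state and are collisions is at most $2Q_j/L$.
\end{lemma}

\begin{proof}
Fix the coins of the explorer and a time $t$. The \emph{history} $\omega$ before query $t$ consists of the transcript and the true identities of all vertices and stubs in it. Suppose its state is sparse. We bound the probability of a collision by $2/L$ in each of two cases.

Suppose first that the queried stub belongs to a junction. Given $\omega$, its partner is uniform among the stubs of the opposite side that are not in exposed edges. By (S1), it belongs to a known vertex with probability at most $(1/L)/(1-1/L)\le2/L$.

Suppose now that the stub is at a vertex $v$ and belongs to a base edge with other endpoint $v'$. Let $C$ be the component of $v$ in the forest of (S3), and let $Z$ be the set of all other known vertices of this base module. We have $v'\notin C$, since otherwise the new edge would close a cycle of length at most $\Delta+1$.

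Call $g\in\Gamma$ \emph{admissible} if $gC\cap Z=\emptyset$. For admissible $g$, let $\omega_g$ arise from $\omega$ by translating $C$ by $g$. Names, stub numbers, seeds and the ends of exposed edges move with the vertices. Every junction stub stays on the same side of the same junction. Hence $\omega_g$ is a possible history with the same transcript, and its state is sparse. It also has the same probability as $\omega$. Indeed, the probability of a history depends only on the number of seeds, the number of vertices that became known in each phase, and the number of exposed edges in each junction.

The histories of the second case thus split into classes $\{\omega_g:g\text{ admissible}\}$, and within a class $g$ is uniform. At most one translation maps a given vertex to another given vertex. So at most $|C||Z|\le|\Gamma|/2$ elements are not admissible. A collision requires $gv'\in Z$, which holds for at most $|Z|\le|\Gamma|/L$ elements. Its conditional probability is therefore at most $2/L$.
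\end{proof}

\subsubsection{Following inner edges requires walks or collisions}

Fix $j\ge1$ and a level-$j$ explorer. An edge, and a query that exposes it, is \emph{inner} if the edge belongs to an inner module. Otherwise it is \emph{outer}, and lies in a junction between two layers of a level-$j$ arm.

For the analysis only, choose $i\in[L]$ uniformly at random and independently of everything else. Call the first $i$ and the last $i$ layers of every level-$j$ arm the \emph{outside}. A query is a \emph{crossing} if its edge has exactly one endpoint outside. Crossings account for the long walks, since every walk from a core layer to an end of the arm uses such an edge. Each query is a crossing for at most one value of $i$, so
\begin{equation}\label{eq:crossings}
\mathbb E[\text{number of crossings}]\le Q_j/L .
\end{equation}

\begin{definition}
A \emph{leak} is a query that is a collision or a crossing. A vertex is \emph{public} if it is outside or became known in the free phase, and \emph{private} otherwise. A \emph{run} is a sequence of $h_j$ inner queries, all made at private vertices, in which each query after the first is made at the vertex discovered by the preceding one. They need not be consecutive in time. A query is \emph{deep} if it is the last query of a run.
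\end{definition}

\begin{lemma}\label{lem:deep}
On either input, with probability $1-o(1)$ the following holds for all $t$. Among the first $t$ queries, the number of deep queries is at most $b$ times the number of leaks.
\end{lemma}

\begin{proof}
Write $h=h_j$, $d=d_{j-1}$ and $D=d_j$. We generate the stub numbers by giving every vertex independent random orders of its in-stubs and of its out-stubs. When a vertex is discovered, its arrival stub is moved to the front. Condition on the input graph, the seeds, the names given in the free phase, the value of $i$, the coins of the explorer, and the orders at all public vertices. Only the orders at private vertices remain random.

\emph{The leaks determine the transcript.}
The \emph{record} of a leak consists of its time, the true identity of the stub at the far end of its edge, and the name and number under which that stub appears in the transcript. There are at most $2D^2n^3\le n^4$ possible records. From the records of all leaks up to time $t$ we can reconstruct the transcript up to time $t$, the set of names of public vertices, and the true identities of these vertices and their stubs. This follows by induction on time, since the transcript determines the next query.
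\begin{itemize}
\item If the query is a leak, its record determines the answer.
\item If it is not a leak and is made at a private vertex, it discovers a vertex that is not outside. That vertex is private, lies in the same copy, is not a seed, and has no terminals. So only one answer is possible.
\item If it is not a leak and is made at a public vertex, we know its true edge. If the discovered vertex is public, we know everything about it. If it is private, again only one answer is possible.
\end{itemize}

\emph{Many deep queries give many disjoint runs.}
A run is determined by its last query. Every vertex has at most $2d$ inner edges, so a query belongs to at most $(2d)^h$ runs. By (P1), each run therefore shares a query with at most $b$ runs, including itself. Suppose the first $t$ queries contain exactly $\lambda$ leaks and more than $b\lambda$ deep queries. Then a greedy choice finds $\lambda+1$ runs among them, no two of which share a query.

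\emph{The union bound.}
Fix $t$, $\lambda$, the records of the leaks, and the times of the last queries of the $\lambda+1$ runs. For given $\lambda$ there are at most $n\cdot n^{4\lambda}\cdot n^{\lambda+1}$ choices. A choice that can occur determines the transcript up to time $t$. So it determines, for each name $x$, the set $S_x$ of numbered stubs of $x$ that are queried in the runs. These sets have total size $(\lambda+1)h$, belong to private vertices, and contain no arrival stub.

The orders at a private vertex have no effect before it is discovered. At that moment, at least $D-1$ stubs of each direction are numbered uniformly at random, and at most $d$ of them belong to inner edges. Given the past, all stubs in $S_x$ thus belong to inner edges with probability at most $(d/(D-1))^{|S_x|}$. We multiply over the names in order of discovery and use (P1). The fixed choice occurs with probability at most $n^{-8(\lambda+1)}$. Hence the lemma fails with probability at most $\sum_{\lambda\ge0}n^{-6-3\lambda}=o(1)$.
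\end{proof}

\subsubsection{Removing one level of arms}

\begin{proof}[Proof of Lemma~\ref{lem:central} for $j\ge1$]
Assume the lemma for $j-1$, and let $\A$ be a level-$j$ explorer. We construct a level-$(j-1)$ explorer $\A'$. Its input consists of all inner modules, and it builds the arms around them itself. The copy number of an inner module tells $\A'$ its arm and its layer.

\emph{Generating the junctions.}
Give every stub of every outer junction an independent uniform \emph{priority} in $[0,1]$. Perform the free phase of $\A$ by breadth-first search from the seeds, and then its query phase. Whenever the partner of an outer stub is needed, take the stub of smallest priority among the still unmatched stubs of the opposite side. Given the run so far, the priorities of these stubs are exchangeable, so the partner is uniform among them. Hence this process has exactly the distribution of a run of $\A$.

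Let $\theta=12\rho_jb$, and call a stub \emph{low} if its priority is at most $\theta$. Call a vertex of a core layer \emph{active} if it is a seed of $\A$ or has a low stub. Vertices are active independently. A vertex $v$ with $x_v\le2d_j$ outer stubs is active with probability
\[
\pi_v=1-(1-\rho_j)(1-\theta)^{x_v}\le\rho_j+2d_j\theta\le\rho_jb^2=\rho_{j-1}.
\]

\emph{The simulation.}
For each of its own seeds $v$, the explorer $\A'$ sees the terminals of $v$, so it knows $x_v$. It declares $v$ active with probability $\pi_v/\rho_{j-1}$. In that case it draws the priorities at $v$, and whether $v$ is a seed of $\A$, from their distribution conditioned on $v$ being active. All other core vertices are inactive. It generates the plain layers completely. This produces the correct distribution, and $\A'$ now knows all low stubs and all seeds of $\A$.

Next, $\A'$ carries out the process above, drawing fresh names and stub numbers for $\A$. When it needs an inner edge that is not yet exposed to it, it makes a query. It \emph{gives up} if the next partner of an outer stub would not be low, or if it needs more than $Q_{j-1}$ queries. If it does not give up, it returns the answer of $\A$. For the analysis, we let the run of $\A$ continue even if $\A'$ gives up. Until that happens, the state of $\A$ inside the inner modules is contained in the state of $\A'$.

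\emph{Only deep queries of $\A$ cost a query of $\A'$.}
Consider the time before $\A'$ gives up. In either phase, a core vertex that is first reached through an outer edge has a low stub, so it is a seed of $\A'$. The seeds of $\A$ in core layers are also seeds of $\A'$. Follow the breadth-first search backwards from a core vertex that became known in the free phase of $\A$. Within $r_j$ steps along inner edges we reach a seed of $\A'$. Since $r_j<r_{j-1}$, the free phase of $\A$ costs $\A'$ no queries.

Now let $\A$ make an inner query at a vertex $v$, and suppose it is not deep. Follow the discovering queries backwards from $v$. After at most $h_j-1$ inner edges we reach a vertex that is public or was discovered through an outer edge. Core layers are never outside, so a public core vertex became known in the free phase. In both cases the distance from $v$ to a seed of $\A'$, inside the inner module, is at most $h_j-1+r_j<r_{j-1}$. So the edge was exposed in the free phase of $\A'$.

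\emph{The simulation rarely gives up.}
On either input, each of the following events has probability $1-o(1)$.
\begin{enumerate}
\item[(E1)] At the end, $\A$ knows at most $5\rho_jbu_j$ vertices of each layer. By \eqref{eq:sizes} and (P4) we have $\rho_ju_j\ge L^j\ge\max\{L,Q_j\}$. Lemma~\ref{lem:seeds} bounds the contribution of the free phase by $4\rho_jbu_j$, and the queries add at most $Q_j$.
\item[(E2)] Each side of each outer junction has at least $6\rho_jb\,d_ju_j$ low stubs. This is half of the expectation, so a Chernoff bound applies.
\item[(E3)] The final state of $\A'$ is sparse. This is the induction hypothesis.
\item[(E4)] The conclusion of Lemma~\ref{lem:deep} holds for $\A$.
\item[(E5)] Fewer than $bR^j/L$ leaks of $\A$ are made in a sparse state. By Lemma~\ref{lem:collisions} and \eqref{eq:crossings}, their expected number is at most $3Q_j/L$. By Markov's inequality, the event fails with probability at most $3/b$.
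\end{enumerate}
Suppose all five events hold. By (E1), at most a $5\rho_jb\le1/L$ fraction of the stubs on a side of an outer junction belong to known vertices. This gives (S1) for the outer junctions. Together with (E2), it also shows that an unmatched low stub is always available. By (E3), the state of $\A$ is therefore sparse as long as $\A'$ has not given up.

Suppose that $\A'$ gives up at query $t$ of $\A$. It must have run out of queries, so the first $t$ queries include at least $Q_{j-1}+1=R^{j-1}$ deep ones. All $t$ queries were made in sparse states. By (E4) and (E5), the number of deep ones is less than
\[
b\cdot bR^j/L\le R^{j-1},
\]
a contradiction. So with probability $1-o(1)$ the simulation is completed and the final state of $\A$ is sparse. This proves (ii). On each input, the acceptance probabilities of $\A$ and $\A'$ differ by $o(1)$. Hence (i) follows from the induction hypothesis.
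\end{proof}

\subsection{Putting it together: The proof of Theorem~\ref{thm:main}}\label{sec:together}

Let $k=\lceil5/\eta\rceil$ and $D=d_k$. Let $M$ consist of $c=\lfloor n/(2Dm_k)\rfloor$ independent copies of $G_k$, or of $B_k$. By \eqref{eq:sizes} we have $m_k=o(n)$, so $cm_k\ge n/(4D)$.

\paragraph{Reducing the degree.}
Number the in-stubs and the out-stubs of every vertex $v$ of $M$ uniformly at random. Replace $v$ by a directed path $v_1\to\dots\to v_{2D}$. Attach its $i$th in-stub to $v_i$ and its $i$th out-stub to $v_{D+i}$, and discard all terminals. Choose a uniformly random bijection $\sigma:V(M)\to[cm_k]$, and give $v_i$ the identifier $2D(\sigma(v)-1)+i$. The remaining identifiers in $[n]$ are isolated vertices. In each neighbor list, the path edge comes first if there is one. The resulting graph $H$ is simple and has in-degrees and out-degrees at most $2$.

Directed cycles of $H$ project to closed directed walks of $M$, and directed cycles of $M$ lift to $H$. So $H$ is acyclic if $M$ is good. Suppose that deleting $z$ edges makes $H$ acyclic. Then deleting at most $Dz$ edges makes $M$ acyclic: for a deleted edge on the path of $v$ we delete all out-edges of $v$, and for any other deleted edge we delete its counterpart in $M$. If $M$ is bad, Lemma~\ref{lem:goodbad} gives $z\ge n/(48\cdot3^kD^2)$. So $H$ is then $\eps$-far from acyclic for
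\[
\eps=\frac1{49\cdot3^kD^2}.
\]
Since $\ln(2D)\le(K+2)^k\ln6$, we have $\eps=\exp(-(1/\eta)^{O(1/\eta)})$.

\paragraph{From a tester to an explorer.}
Consider an $\eps$-tester that makes at most $L^{k-1}$ queries. A level-$k$ explorer on $M$ can simulate it on $H$ by assigning the values of $\sigma$ as they are needed. Since $r_k=0$, the free phase gives the explorer just the seeds, in random order.

If the tester uses an identifier whose value of $\sigma$ is unassigned, the explorer assigns this value to the first seed that has none. If an edge leads to a vertex without a value, that vertex gets a uniformly random unused one. Whenever a vertex gets its value, the explorer draws a fresh uniform numbering of its stubs for $H$. Each query of the tester then needs at most one query of the explorer, and $L^{k-1}\le Q_k$.

The ordered seeds can be viewed as a prefix of a uniformly random order of $V(M)$. The first vertex without a value in that order is uniform among all vertices without a value. So the simulation is exact unless the seeds run out. At most $2L^{k-1}$ values are assigned, while the expected number of seeds is at least $\rho_km_k\ge L^{k+1}$. By a Chernoff bound, the seeds run out with probability $o(1)$.

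By Lemma~\ref{lem:central}, the acceptance probabilities of the tester for good and bad $M$ differ by $o(1)$. But they must differ by at least $1/3$. So every $\eps$-tester makes more than $L^{k-1}=\Theta(n^{1-5/(k+4)})$ queries. Since $5/(k+4)<\eta$, this is at least $n^{1-\eta}$ for large $n$. \qed

\section{Conclusions}

We showed that testing acyclicity of bounded degree directed graphs requires $n^{1-\eta}$ queries for a constant $\eps=\eps(\eta)$, even when edges can be followed in both directions. The same bound follows for \textbf{\emph{finding a directed cycle}} in a graph that is $\eps$-far from acyclic. It also follows for estimating the size of a \textbf{\emph{minimum feedback arc set}} within an additive error of $\eps n/2$. An algorithm for either task would give a tester.

Reading the whole graph takes $O(n)$ queries, so $1$ is the best exponent that is valid for all constant $\eps$. Our result does not determine the exponent for a given $\eps$, and it does not give a linear lower bound for any fixed $\eps$. We have not tried to optimize the dependence of $\eps$ on $\eta$.

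\end{document}
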